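\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{recurrence}[theorem]{Recurrence}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\Seg}{\Lambda^{\mathrm{seg}}}

\title{The Sharp Exponent for Lower Envelopes of\\ Polynomials of Degree Six and Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lower envelope of $n$ polynomials of degree $s$ has at most $\lambda_s(n)$ pieces, where $\lambda_s$ is the extremal function of order-$s$ Davenport-Schinzel sequences. The growth of $\lambda_s$ is now understood at every order. It has long been asked whether polynomials attain it and, if they do not, what the correct bound is.

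We determine the correct bound, up to a factor polynomial in $\alpha(n)$, at the first two orders where the exponent in $\lambda_s$ is nonlinear. The largest envelope of $n$ polynomials of degree 6 or 7 has
\[
n\cdot 4^{\alpha(n)}\cdot\alpha(n)^{O(1)}
\]
pieces, whereas $\lambda_6(n)$ and $\lambda_7(n)$ are $n\cdot 2^{(1/2+o(1))\alpha^2(n)}$. The same bound holds for quartic and quintic segments. The proof shows that high-order near-tangency between polynomials is transitive in a weak sense that the envelope sequence does not record.
\end{abstract}

\section{Introduction}

How many pieces can the pointwise minimum of $n$ real polynomials of degree at most $s$ have? Call the answer $\Lambda_s(n)$. Two such polynomials cross at most $s$ times. Listing the pieces from left to right therefore gives a sequence with no immediate repetition and no alternation $a\cdots b\cdots a\cdots b\cdots$ of length $s+2$. This is a Davenport-Schinzel (DS) sequence of order $s$~\cite{DS65}, and so $\Lambda_s(n)\le\lambda_s(n)$.

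This reduction looks at polynomials two at a time. It ignores, for example, the identity $(a-b)-(a'-b)=a-a'$, which ties together the behavior of three of them. We show that this identity changes the answer, and we find by how much.

\subsection{Notation and Terminology}

A \emph{segment of degree $e$} is a polynomial of degree at most $e$ restricted to a nondegenerate closed interval, its \emph{domain}. Let $\Seg_e(n)$ be the largest number of pieces in the lower envelope of $n$ such segments, with distinct underlying polynomials. The two endpoints account for at most two extra alternations, so $\Seg_e(n)\le\lambda_{e+2}(n)$.

We use the following version of Ackermann's function, where a parenthesized superscript denotes iteration:
\[
F_0(u)=u+1,\qquad F_i(u)=F_{i-1}^{(u)}(u),\qquad \alpha(n)=\min\{i : F_i(2)\ge n\}.
\]
This $\alpha$ is within an additive constant of the usual ones, which does not affect any bound below.

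\subsection{A Short History of Realizability}

Hart and Sharir~\cite{HS86}, Agarwal, Sharir, and Shor~\cite{ASS89}, Nivasch~\cite{Niv10}, and Pettie~\cite{Pet15} proved that
\begin{equation}\label{eq:DS}
\lambda_s(n)=\begin{cases}
\Theta(n\alpha(n)) & s=3,\\
\Theta(n2^{\alpha(n)}) & s=4,\\
\Theta(n\alpha(n)2^{\alpha(n)}) & s=5,\\
n\cdot2^{(1+o(1))\alpha^t(n)/t!} & s\ge6,\ t=\lfloor (s-2)/2\rfloor.
\end{cases}
\end{equation}
Much less is known on the geometric side. Wiernik and Sharir~\cite{WS88} proved $\Seg_1(n)=\Theta(n\alpha(n))$. Shor simplified their construction and obtained $\Lambda_4(n)=\Omega(n\alpha(n))$; see~\cite{SA95,Mat02}. In the other direction, Nivasch~\cite{Niv17} showed that chords of a parabola cannot realize all the Hart--Sharir sequences, though without deriving a smaller upper bound. Pettie~\cite{Pet15} asks whether the Wiernik--Sharir theorem extends to polynomials and polynomial segments of higher degree.

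\subsection{New Results}

\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, for all sufficiently large $n$, each of $\Lambda_6(n)$, $\Lambda_7(n)$, $\Seg_4(n)$, and $\Seg_5(n)$ lies between
\[
c\cdot n\,4^{\alpha(n)}\qquad\text{and}\qquad n\,4^{\alpha(n)}\alpha(n)^{C}.
\]
\end{theorem}

The binary logarithm of the number of pieces per function is thus $2\alpha(n)+O(\log\alpha(n))$, in place of the $(1/2+o(1))\alpha^2(n)$ allowed by~\eqref{eq:DS}. The main contribution is the upper bound with its exact base 4. The construction showing that this base is optimal passes through $\Lambda_4(n)=\Theta(n2^{\alpha(n)})$. We do not settle degrees $s\ge8$; Section~\ref{sec:discussion} identifies the obstacle.

\subsection{Organization}

Section~\ref{sec:tour} describes the proof informally. Section~\ref{sec:algebra} contains the algebra, and Section~\ref{sec:basic} decomposes the envelope. Section~\ref{sec:recurrence} derives and solves the recurrences that give the upper bound. Section~\ref{sec:lb} gives the lower bound, and Section~\ref{sec:discussion} lists open problems. Two calculations are placed in the appendices.

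\section{A Tour of the Argument}\label{sec:tour}

Informally, a \emph{$d$-lens} is an interval in which two functions both appear on the envelope and cross at least $d-1$ times. We cut the functions so as to destroy first the 6-lenses, then the 4-lenses, and finally the 2-lenses. Cutting curves to destroy lenses is an idea of Tamaki and Tokuyama~\cite{TT98}. The first round multiplies the number of fragments by a polynomial in $\alpha$. Each of the other two costs a further factor of about $2^\alpha$. For 2-lenses this is essentially the order-4 DS bound. For 4-lenses it is false for general DS sequences.

To see why, recall the method of~\cite{HS86,ASS89,Niv10}. The functions are sorted into layers by the length of their span. Each layer is then contracted and analyzed separately, one level lower in Ackermann's hierarchy. A 4-lens between functions in different layers disappears in this step. In the extremal order-6 sequences it leaves no trace.

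With polynomials it does leave a trace. If $a-b$ resembles $(x-x_1)^4$ and $a'-b$ resembles $(x-x_2)^4$, then $a-a'$ has three roots nearby. Two of them may be complex, so we count crossings by Descartes' rule of signs. With that convention, among many functions that form 4-lenses with a common $b$, some form 4-lenses with each other.

The new lenses may again join different layers, and there are far too many layers for the pigeonhole principle to help at a single $b$. We therefore color each $b$ by the layers of a few of its partners. The bound for 2-lenses, applied inside a color class, forces many 4-lenses within that class. Partners can be passed along these lenses until many from one layer meet at one function. This restores the lost lenses inside the layers, and we show that doing so costs only a factor 2 per level.

\section{Sign Variations}\label{sec:algebra}

Through Section~\ref{sec:recurrence} we fix $n$ polynomials of degree at most 7, or $n$ segments of degree 5, whose envelope has $M$ pieces. Choose one \emph{sample} inside each piece, avoiding domain endpoints and the roots of all differences. A sample is a \emph{contact} of the function that is lowest there.

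For an interval $J=[z,z']$ whose endpoints are samples, let $\var(p;J)$ be the number of sign changes among the coefficients of
\[
\tilde p(y)=(1+y)^7\,p\!\left(\frac{z+z'y}{1+y}\right).
\]
For functions $a,b$ defined on $J$, write $v(a,b;J)=\var(a-b;J)$. We use the following classical facts; see~\cite{Eig08,SM16}. The number $\var(p;J)$ is at most $\deg p$. It is at least the number of roots in $J$ and has the same parity. It is \emph{superadditive}, meaning at least the sum of its values on subintervals with disjoint interiors. In particular, $v(a,b;J)\ge1$ if $J$ contains contacts of both $a$ and $b$.

Suppose $p(z)>0$ and $\var(p;[z,z'])=4$. The indices $0,\ldots,7$ of $\tilde p=\sum p_ky^k$ split into five consecutive \emph{runs}, numbered $0,\ldots,4$, in which the nonzero coefficients have signs $+,-,+,-,+$. Zero coefficients join the preceding run. Let $\gamma_p(k)$ be the run containing $k$, and put $y(x)=(x-z)/(z'-x)$.

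\begin{lemma}\label{lem:runs}
There is a constant $C_0$ such that, for such a $p$ and $z<x<z'$:
\begin{enumerate}
\item If $\var(p;[z,x])=4$ and $y\ge C_0y(x)$, the largest term $|p_k|y^k$ of each run exceeds every term of the earlier runs.
\item If $\var(p;[x,z'])=4$ and $0<y\le y(x)/C_0$, it exceeds every term of the later runs.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:runs}. The next lemma is the weak transitivity that we need.

\begin{lemma}\label{lem:transfer}
There is a constant $K$ with the following property. Let $J_1,\ldots,J_K$ be disjoint subintervals of $D$, each containing a contact of $b$. For each $p$, let $a_p,a'_p$ be functions such that both $a\in\{a_p,a'_p\}$ satisfy
\[
v(a,b;J_p)\ge3\qquad\text{and}\qquad v(a,b;D)\le4 .
\]
Then $v(a_p,a'_q;D)\ge3$ for some $p\ne q$.
\end{lemma}

\begin{proof}
Take a contact of $b$ from every second interval. Color each triple of these contacts by which of its two gaps is longer. By Ramsey's theorem, after a reflection if necessary, we obtain contacts $z_0<z_1<\cdots<z_m$ with $z_{r+1}-z_0\ge2(z_r-z_0)$, where $m$ is as large as we wish. Use the coordinate $y$ of $H=[z_0,z_m]$, in which $y(z_{r+1})\ge2y(z_r)$.

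Each $I_r=[z_r,z_{r+1}]$ contains some $J_p$. The differences $a_p-b$ and $a'_p-b$ are positive at its endpoints, so each has exactly four variations on $I_r$ and on $H$. By the pigeonhole principle there are two such intervals, separated by a factor $C_0^2$ in the $y$-coordinate, with the same pair $(\gamma,\gamma')=(\gamma_{a_p-b},\gamma_{a'_p-b})$.

Each of $\gamma,\gamma'$ increases in four of its seven steps and is constant in the other three. Hence $\gamma-\gamma'$ cannot take both a value $\ge2$ and a value $\le-2$. Interchanging primed and unprimed functions if necessary, assume $\gamma-\gamma'\le1$. Let $g=a_p-b$ come from the left interval and $h=a'_q-b$ from the right one. Fix a $y$ to which Lemma~\ref{lem:runs}(1) applies for $g$ and Lemma~\ref{lem:runs}(2) applies for $h$.

Let $k_j$ index the largest term in run $j$ of $g$. If $|g_{k_j}|>|h_{k_j}|$ for all $j$, then $g-h$ has at least four variations. Otherwise let $j$ be largest with $|h_{k_j}|\ge|g_{k_j}|$, and let $j'=\gamma'(k_j)\ge j-1$. For $i<j'$, the largest term in run $i$ of $h$ exceeds $|h_{k_j}|y^{k_j}$, and hence exceeds every term of $g$ with index at most $k_j$. At its index, $g-h$ has sign $(-1)^{i+1}$. If $j'=j-1$, then $g_{k_j}$ and $h_{k_j}$ have opposite signs, so $g-h$ has sign $(-1)^j$ at $k_j$.

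In either case the signs $(-1)^1,\ldots,(-1)^j$ occur in order at indices at most $k_j$. They are followed by $(-1)^{j+1},\ldots,(-1)^4$ at $k_{j+1},\ldots,k_4$. Thus $g-h=a_p-a'_q$ has at least three variations on $H\subseteq D$.
\end{proof}

Take $a'_p=a_p$ and recall that the Ramsey number $r(K,R)$ is at most $R^K$.

\begin{corollary}\label{cor:clique}
Given $R^K$ intervals $J_p$ and functions $a_p$ as in Lemma~\ref{lem:transfer}, some $R$ of the functions satisfy $v(a_p,a_q;D)\ge3$ pairwise.
\end{corollary}

\section{Basic Decompositions}\label{sec:basic}

Assume $n$ is large and $M\ge n$. Write $\alpha=\alpha(n)$, and write $\poly$ for a factor $\alpha^{O(1)}$.

\subsection{Cells and the Scale Tree}

Number the samples from 0. A \emph{cell of height $h$} is the closed interval spanned by the samples with numbers in $[j2^h,(j+1)2^h)$. We regard cells as the nodes of a binary tree. At each height $h\le\lceil\log_2 M\rceil$ there are at most $2M2^{-h}$ cells. A contact $x$ of $f$ \emph{branches at $h$} if its cell of height $h$ has a contact of $f$ that is outside its cell of height $h-1$.

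The heights are organized in a second tree. A \emph{node} of level $i$ with \emph{floor} $u$ is the set of integers in $(u,F_i(u)]$. When $i\ge1$ it is the union of $u$ consecutive nodes of level $i-1$, its children. The root has level $\alpha$ and floor $h_0=\alpha^4$, and it extends beyond $\log_2M$.

Given a sample and a node $Y$, remove the cell around the sample whose height is the floor of $Y$ from the one whose height is $\max Y$. The remaining samples form two intervals, the left and right \emph{flanks} of $Y$ around that sample.

\begin{lemma}\label{lem:prune}
We can retain $M/\poly$ contacts so that each function has at most one in each cell of height $h_0$, and each contact branches at no more than $L=(\alpha+1)^7$ heights.
\end{lemma}

\begin{proof}
Keep one contact per function in each cell of height $h_0$. Since $\lambda_7(m)=O(m\log m)$, this retains $\Omega(M/h_0)$ contacts. Let $k=2^{\alpha^3}$ and discard the contacts of functions having more than $k$. By~\eqref{eq:DS}, at most $\lambda_7(M/k)+2M2^{-h_0}=o(M/h_0)$ are lost.

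The \emph{zones} of a height $h$ are the later siblings of the nodes containing $h$. They are disjoint, and there are at most $\alpha h$ of them. Call a function \emph{wide} at a cell of height $h$ if it has a contact there and contacts in eight flanks of zones of $h$ around that cell. Two functions cannot use the same eight flanks, since they would form an alternation of length 9. Discard the contacts of each function in the cells at which it is wide. The loss is at most
\[
\sum_{h>h_0}2M2^{-h}(2\alpha h)^8k=o(M/h_0).
\]

Let $\Sigma$ be the set of branching heights of a surviving contact. Each $h\in\Sigma$ has at most seven zones that meet $\Sigma$. The numbers of these zones at each level determine $h$ within $\Sigma$, by descent from the root. Hence $|\Sigma|\le\binom{\alpha+7}{7}\le L$.
\end{proof}

From now on \emph{contact} means a retained contact. The cells are unchanged. The statements below remain valid if more contacts are discarded, since this creates no new branchings.

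\begin{lemma}\label{lem:thin}
Consider pairs $(J,C)$ in which the intervals $J$ are disjoint and $J$ contains the first or last contact of $f$ in the cell $C$. For at least a $1/(2L+2)$ fraction of the pairs, the cells are pairwise disjoint.
\end{lemma}

\begin{proof}
The sets of contacts of $f$ in these cells form a laminar family in which chains have at most $L+1$ members. Each set arises from at most two pairs. Take a largest antichain.
\end{proof}

\subsection{Lenses}

\begin{definition}
For even $d$, a \emph{$d$-lens} is a triple $(a,b,J)$ where $J$ lies in both domains, contains contacts of both functions, and has $v(a,b;J)\ge d-1$. A \emph{packing} is a set of lenses in which those involving any one function have disjoint intervals. Let $\nu_d$ be the largest size of a packing of $d$-lenses.
\end{definition}

\begin{lemma}\label{lem:six}
$\nu_6\le(3L+2)n$.
\end{lemma}

\begin{proof}
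Discard the at most $2n$ lenses that contain the first or last contact of one of their functions. In a remaining lens $(a,b,J)$, both functions have contacts on both sides of $J$. For polynomials this forces five variations on $J$ and one on each side. For segments there are five on $J$ and none outside. Name the functions so that $a<b$ at the right end of $J$, and so $b<a$ at the left end. In both settings, on each side of $J$, all contacts of $a$ precede all contacts of $b$.

Choose contacts $x_a,x_b\in J$ of $a$ and $b$. Let $C_a$ be the smallest cell containing $x_a$ and the last contact of $a$. Let $C_b$ be the smallest cell containing $x_b$ and the first contact of $b$. Each function has at most $L$ cells of each kind. Discard the leftmost lens for each pair $(a,C_a)$ and the rightmost for each pair $(b,C_b)$.

For a remaining lens, $C_a$ contains a contact of $a$ to the left of $J$. It therefore contains $J$ and the first contact of $b$, so $C_b\subseteq C_a$. By symmetry $C_a=C_b$. Now $x_a$ is in the left half of this cell and $x_b$ is in the right half. Only one lens for each $(a,C_a)$ can meet both halves.
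\end{proof}

\section{A Recurrence for Lenses}\label{sec:recurrence}

Let $d\in\{2,4\}$. An \emph{arc} $a$ is a function together with a cell $D_a$ in its domain, such that both halves of $D_a$ contain contacts of the function. Let $\sigma(a)$ be the height of $D_a$. A set of arcs is \emph{tame} if arcs of the same function have disjoint cells, and distinct arcs satisfy
\[
v(a,b;D_b)\le d\quad\text{whenever $D_b\subseteq D_a$ and $a$ has a contact in $D_b$.}
\]
Fix a tame set. The arcs \emph{of} a node $N$ are those with $\sigma(a)\in N$. Let $P(N)$ be the largest size of a packing of $d$-lenses between arcs of $N$, where each lens lies in the cells of both its arcs. Define
\[
\|N\|=(\text{number of arcs of }N)+\sum_{h\in N}M2^{-h/d}.
\]
This quantity is additive over the children of $N$.

\begin{lemma}\label{lem:core}
There is an $X_d=\poly$ such that $P(N)\le X_d\,2^i\|N\|$ for every node $N$ of level $i$.
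\end{lemma}

We use this lemma through a corollary. A \emph{strip} is a function together with an interval in its domain. Strips of the same function are required to be disjoint.

\begin{corollary}\label{cor:strips}
Let $N$ have level $i$ and floor $u$. Suppose that the contacts are covered by $m$ strips of their functions. Suppose that each strip lies in a cell of height $\max N$ and has at most two contacts in any cell of height $u$. If no $(d+2)$-lens lies inside strips of both its functions, then
\[
\nu_d\le\poly\cdot2^i\,(m+M2^{-u/d}).
\]
\end{corollary}

\begin{proof}
Take the maximal cells inside a strip that contain contacts of its function. Their parents lie on two root-to-leaf paths. A contact in the lowest cell attached to a path branches at the parent of each of the others, so there are $O(L)$ such cells. Shrink each to the smallest cell with the same contacts.

Those of height at most $u$ have at most two contacts and account for at most two lenses each. The others are a tame set of arcs of $N$. At most two lenses of a function in a packing meet one of its cells without lying inside it. Lemma~\ref{lem:core} bounds the number of remaining lenses.
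\end{proof}

We prove Lemma~\ref{lem:core} first for $d=2$ and then for $d=4$. The arguments are presented together; the second uses Corollary~\ref{cor:strips} for $d=2$.

Fix $N$, of level $i$, and consider only its arcs and descendants. Let $P_j$ be the sum of $P(N')$ over its descendants of level $j$, with $P_j=P_0$ for $j<0$. Set
\[
g=\lceil\log_2(C_1\alpha L)\rceil,\qquad R=4\alpha3^g=\poly,
\]
where $C_1$ is a sufficiently large constant.

\subsection{Marks and Cliques}

\begin{lemma}\label{lem:extreme}
Let $D_b\subseteq D_a$, and let $(a,b,J)$ be a $d$-lens with $J\subseteq D_b$.
\begin{enumerate}
\item The arcs $a$ and $b$ do not both have contacts in $D_b$ on both sides of $J$.
\item If a cell $C\supseteq J$ is a proper descendant of $D_b$, then $J$ contains the first or last contact of $a$ in $C$. If $v(a,b;J)=d$, it contains all contacts of $a$ in $C$.
\end{enumerate}
\end{lemma}

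\begin{proof}
A failure of (1) gives $d+1$ variations. For (2), note that $b$ has a contact $x\in D_b\setminus C$. If $a$ has contacts in $C$ on both sides of $J$, parity gives $d$ variations between them. There is one more on the way to $x$, contrary to tameness. If $v(a,b;J)=d$, then $a-b$ has constant sign on $D_b\setminus J$, and it is positive at $x$.
\end{proof}

\begin{definition}
A \emph{mark} of weight $\omega\in\{1,2\}$ consists of four arcs $a,b_1,b_2,b_3$ and a cell $J\subseteq D_{b_3}$, subject to two conditions.
\begin{itemize}
\item All four arcs have contacts in $J$, and each pair has at least $d-2+\omega$ variations on $J$.
\item The heights $\sigma(b_3)<\sigma(b_2)<\sigma(b_1)<\sigma(a)$ lie in four different children of one node.
\end{itemize}
The mark \emph{belongs} to that node and has its level. We call $a$ its \emph{owner} and $b_2$ its \emph{base}.

A \emph{$j$-system} is a set of marks of level at most $j$ in which marks with the same owner have disjoint cells, and each sample lies in at most $4R(\alpha-j+1)$ marks with any one base. Let $W_j$ be the largest total weight of a $j$-system. Thus $W_0=0$.
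\end{definition}

A \emph{clique} of weight $\omega$ at a cell $J$ is a set of $R$ arcs whose cells contain $J$, which have contacts in $J$, and which pairwise have at least $d-2+\omega$ variations on $J$.

\begin{lemma}\label{lem:sort}
The members of a clique of arcs of a level-$j$ node can be divided into:
\begin{enumerate}
\item owners of marks at $J$ that have weight $\omega$, have level at most $j$, and use only arcs of the clique;
\item pairs whose heights lie in a common node of level $\max\{j-g,0\}$;
\item at most $3^g$ others.
\end{enumerate}
\end{lemma}

\begin{proof}
Members that own no such mark occupy at most three children of any node. They therefore occupy at most $3^g$ nodes of level $\max\{j-g,0\}$. Pair them within these nodes.
\end{proof}

\begin{recurrence}\label{rec:P}
$P_0\le2\|N\|$, and $P_i\le O(L)\,(W_i+P_{i-g})+\poly\cdot\|N\|$.
\end{recurrence}

\begin{proof}
Name the arcs of each lens $(a,b,J)$ in a packing so that $D_b\subseteq D_a$. By Lemma~\ref{lem:extreme}(1), $J$ contains the first or last contact in $D_b$ of $a$ or of $b$. At level 0 we have $D_a=D_b$, which gives the first claim.

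In general, discard the lenses containing the first or last contact of $b$ in $D_b$. By Lemma~\ref{lem:thin} we can keep a $1/(2L+2)$ fraction of the rest so that, for each $a$, the cells $D_b$ are disjoint. For each $b$, all but $R^K$ of its partners $a$ can be grouped into cliques of weight 1 at $D_b$. This is immediate for $d=2$ and follows from Corollary~\ref{cor:clique} for $d=4$.

Apply Lemma~\ref{lem:sort}. The cliques containing any one arc have disjoint cells. Hence the resulting marks form an $i$-system and the pairs form a packing. Together they include at least half the members of each clique.
\end{proof}

\subsection{Linking}

For a mark $x$ belonging to $N'$, let $w(x)$ be the largest height in the child of $N'$ that contains $\sigma(b_2)$. Let $C(x)$ be the cell of height $w(x)$ containing the cell of the mark. The next lemma says that marks cannot be colored so as to avoid monochromatic cliques.

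\begin{lemma}\label{lem:link}
Let $N'$ have level $j$ and floor $u$. Let $\mathcal X$ be a set of marks from a $j$-system, all belonging to $N'$, whose pairs $(\text{owner},C(x))$ are distinct. Color them with at most $u^5$ colors so that the color determines $w(x)$. Suppose that no $R$ marks with the same color and the same $C(x)$ have owners forming a clique at $C(x)$. Then $|\mathcal X|\le\poly\cdot2^j\|N'\|$.
\end{lemma}

\begin{proof}
For $d=2$, any $R$ such owners form a clique of weight 1. Thus $|\mathcal X|\le Ru^5\cdot2M2^{-u}$, which suffices.

Let $d=4$. Put $K'=8(K+2)$ and $T=(2L+2)K'R^K$. We shall choose $Q=\poly\cdot2^j$ below. Keep a $1/\poly$ fraction of $\mathcal X$ so that marks with the same base have disjoint cells. Divide the marks of each base, from left to right, into \emph{rows} of $K'TQ$ marks, and discard the remainder. Divide each row into $K'$ \emph{parts} and each part into $T$ groups of $Q$ marks. The interval spanned by a group is a strip of the base.

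Call the first mark of each part its \emph{leader}, and color each row by the list of colors of its $K'$ leaders. We claim that each row color occurs at most $2M2^{-u/2}$ times. Since there are at most $u^{5K'}$ row colors and $u\ge h_0$, the lemma follows. Suppose some color has $S>2M2^{-u/2}$ rows.

\paragraph{Step 1: most strips form 4-lenses.}
For this step only, retain just one contact of the base in each mark of these rows. By Lemma~\ref{lem:extreme}(2), applied to $b_2$ and $b_3$, each function then has at most two contacts in a cell of height $u$.

Take a maximal matching of the strips, where two may be matched if a 4-lens of their functions lies inside both. Let $U$ strips be unmatched, and retain only their contacts. Pairing distinct functions in each cell of height $u$ gives a packing of at least $QU/4-M2^{-u}$ lenses with $d=2$. Corollary~\ref{cor:strips} gives
\[
QU/4-M2^{-u}\le Y2^j(U+M2^{-u/2})
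\]
for some integer $Y=\poly$. With $Q=8Y2^j$ we get $U\le2M2^{-u/2}<S$. At least half of the strips are therefore matched.

\paragraph{Step 2: leaders are passed to other bases.}
Let $D(\rho)$ be the smallest cell containing a row $\rho$. The rows of two matched strips have nested cells. Call the strip whose row has the smaller cell \emph{lower}, breaking ties arbitrarily. There are at least $K'TS/4$ lower strips.

From each row repeatedly remove $K$ lower strips lying in $K$ different parts, none of them the first or last part. At most $(K+2)T=K'T/8$ lower strips remain per row. We obtain at least $TS$ such $K$-tuples.

Consider a tuple from a row $\rho$ with base $b$. Apply Lemma~\ref{lem:transfer} with $D=D(\rho)$. Take the $J_p$ to be the spans of the $K$ parts, the $a_p$ to be the owners of their leaders, and the $a'_p$ to be the bases of the strips matched to the tuple. All these arcs have contacts in $D(\rho)$ and cells containing $D(\rho)$, so tameness supplies the upper bound of four variations. We obtain a leader's owner $a$ and a matched strip's base $B$ with
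\[
v(a,B;D(\rho))\ge3 .
\]
Charge the tuple to the row containing that strip of $B$.

\paragraph{Step 3: leaders of one color meet.}
Some row $\rho^*$, with base $B$, receives $T$ charges. For $T/K'$ of them the leader has the same position in its row, and hence the same color. These charges use different strips of $\rho^*$, so their lenses from Step 1 are disjoint.

In each case $b$ has contacts in $D(\rho)$ on both sides of the lens, namely in the first and last parts of $\rho$. By Lemma~\ref{lem:extreme}(1), the lens contains the first or last contact of $B$ in $D(\rho)$. By Lemma~\ref{lem:thin}, some $R^K$ of the cells $D(\rho)$ are pairwise disjoint.

Let $w$ be the height determined by the color of these leaders. The row $\rho^*$ has a leader of that color too, so $\sigma(B)\le w<\sigma(a)$ for each of their owners $a$. Tameness gives $v(a,B;D_B)\le4$. By Corollary~\ref{cor:clique}, some $R$ of the owners pairwise have at least three variations on $D_B$. The cell of height $w$ containing $D_B$ is $C(x)$ for each of their marks $x$. This is a forbidden clique.
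\end{proof}

\subsection{Descending One Level}

\begin{recurrence}\label{rec:W}
For $1\le j\le i$,
\[
W_j\le(1+1/\alpha)\left(2W_{j-1}+28P_{j-g}+\poly\cdot2^j\|N\|\right).
\]
\end{recurrence}

\begin{proof}
Take a $j$-system of weight $W_j$. Divide its level-$j$ marks into \emph{bundles} according to their owner and their cell $C(x)$. By Lemma~\ref{lem:extreme}(2), applied with $b_1$, each bundle has weight at most 2.

Consider a bundle with owner $a$ that belongs to a node $N'$ with floor $u$. Let $Z$ be the child of $N'$ containing $\sigma(a)$. Let $F\supseteq C(x)$ be the cell whose height is the floor of $Z$. For a given $a$, these cells $F$ all have the same height. The children of $N'$ between $w(x)$ and $Z$ have disjoint flanks around $C(x)$. Call such a flank a \emph{witness} if it contains a contact of $a$.

Color the bundle by $w(x)$, by $Z$, and by the child and side of two of its witnesses, or of all of them if there are fewer than two. This uses at most $u^5$ colors. Repeatedly set aside $R$ bundles with the same color and the same $C(x)$ whose owners form a clique there. By Lemma~\ref{lem:link}, applied to one mark per bundle, the other bundles have total weight at most $\poly\cdot2^j\|N\|$. Delete them.

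If the color of a clique records $t$ witnesses, its members pairwise have at least $d-1+t$ variations on $F$. Tameness rules out $t=2$. Thus every remaining bundle has $t\le1$ witnesses, and its clique is a clique of weight $1+t$ at $F$, consisting of arcs of the level-$(j-1)$ node $Z$.

\paragraph{The weight inside $F$.}
Fix a pair $(a,F)$ with a remaining bundle. By disjointness, all marks of $a$ that meet $F$ lie inside it. We claim that their total weight is at most 4, and at most 2 if none of the bundles among them has a witness.

Consider first a mark of level less than $j$, or a level-$j$ mark without a witness. It contains the first or last contact of $a$ in $F$, and it contains all of them if its weight is 2. This follows from Lemma~\ref{lem:extreme}(2), with $C=F$ in the first case and $C=C(x)$ in the second. The bound of 2 follows.

If some bundle has a witness, let $Y$ be the child of $N'$ containing the height of the smallest cell that holds all contacts of $a$ in $F$. Group these contacts by the cells whose height is the floor of $Y$. A bundle with a witness has one in a flank of $Y$, and it has no other. So the contacts of $a$ in its cell $C(x)$ are exactly the first group or the last group. Consequently every mark of $a$ in $F$ contains an end of one of these two groups, and a mark of weight 2 contains a whole group. Each group accounts for weight at most 2, which proves the claim. The claim remains true after deleting further bundles.

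\paragraph{The new system.}
Apply Lemma~\ref{lem:sort} to each clique at its cell $F$, and delete the bundles of members of types (2) and (3). Each $(a,F)$ occurs in at most four cliques, so at least one seventh of the pairs of type (2) form a packing. Their bundles weigh at most $28P_{j-g}$. Those of type (3) weigh at most $(2\cdot3^g/R)W_j=W_j/(2\alpha)$.

For each $(a,F)$ that still has a bundle, replace all marks of $a$ in $F$ by one mark at $F$ from Lemma~\ref{lem:sort}. Use a bundle with a witness if there is one, so that the new mark has weight 2. By the claim, at least half the weight survives. The marks of each owner remain disjoint and have level at most $j-1$. At most $4R$ new marks with a given base contain any sample. The result is a $(j-1)$-system, and the recurrence follows.
\end{proof}

\subsection{Solving the Recurrences}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
By induction on the level and Recurrence~\ref{rec:P}, we have $P_{j-g}\le(X_d2^{j-g}+2)\|N\|$ for $j\le i$. Since $(1+1/\alpha)^i\le e$, unrolling Recurrence~\ref{rec:W} gives
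\[
W_i\le O(\alpha)\,2^i\left(X_d2^{-g}+\poly\right)\|N\|.
\]
Recurrence~\ref{rec:P} then gives
\[
P_i\le\left(O(\alpha L)2^{-g}X_d+\poly\right)2^i\|N\|.
\]
The constant in $O(\alpha L)$ is absolute, and the $\poly$ term does not depend on $X_d$. For large $C_1$ the coefficient of $X_d$ is at most $1/2$. Take $X_d$ to be twice the $\poly$ term.
\end{proof}

\subsection{The Upper Bound of Theorem~\ref{thm:main}}

Begin with one strip per function, consisting of its domain within the span of the samples. While some $(d+2)$-lens lies inside two strips, choose one whose right endpoint is leftmost. Cut both strips at that endpoint, making the point itself a strip of each function. The chosen lenses form a packing, so we finish with at most $n+4\nu_{d+2}$ strips. Corollary~\ref{cor:strips}, applied at the root, yields
\[
\nu_d\le\poly\cdot2^\alpha\left(n+\nu_{d+2}+M2^{-h_0/d}\right)\qquad(d=2,4).
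\]
With Lemma~\ref{lem:six}, this gives $\nu_2\le\poly\cdot4^\alpha(n+M2^{-h_0/4})$.

On the other hand, all but $2n$ contacts lie in a cell of height $h_0$ that is contained in the domain of their function. Pairing these contacts within each cell gives $\nu_2\ge M/\poly-n-M2^{-h_0}$. Since $h_0=\alpha^4$, the terms involving $2^{-h_0}$ and $2^{-h_0/4}$ are negligible. Hence $M\le\poly\cdot4^\alpha n$. \qed

\section{Lower Bounds}\label{sec:lb}

Our construction is a geometric form of the composition and shuffling operations of~\cite{ASS89,Niv10,Pet15}. As in~\cite{WS88}, small copies of one arrangement are placed inside another. The additional requirement is that every block be nearly the same prescribed arrangement of polynomials.

\subsection{Layouts, Substitution, and Doubling}

Fix $d\in\{2,4\}$. We consider finite indexed families of polynomials of degree at most $d+2$ in which the coefficients of $x^{d+2}$ are nonnegative. The envelope of a family is denoted $E$. A \emph{template} $q=(q_1,\ldots,q_j)$ is a list of polynomials of degree at most $d$. Let $\kappa(q)$ be the largest of their coefficients of degree $d$.

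\begin{definition}
A \emph{site} consists of a point $x_0$, a nonzero scale $w$ of either sign, a polynomial $P$ of degree less than $d$, and $j$ different \emph{members} $f_1,\ldots,f_j$ of the family. Its local coordinates are
\[
u=(x-x_0)/w,\qquad f^\flat(u)=w^{-d}(f-P)(x_0+wu).
\]
An \emph{$\epsilon$-layout of $q$} is a family with a set of sites whose \emph{windows} $|u|\le1/\epsilon$ are disjoint, such that at each site:
\begin{enumerate}
\item all coefficients of $f_p^\flat-q_p$ are less than $\epsilon$ in absolute value;
\item every non-member is strictly above $E$ on the window;
\item the \emph{guard} $P+(\kappa(q)+\epsilon)(x-x_0)^d$ is strictly above $E$ on every other window.
\end{enumerate}
\end{definition}

These conditions survive small perturbations. An $(\epsilon/2)$-layout of a template sufficiently close to $q$ is an $\epsilon$-layout of $q$. We may therefore perturb templates freely.

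\begin{lemma}[Substitution]\label{lem:subst}
Let $\mathcal K$ be an $\epsilon$-layout of $q$. Let $A$ be a template consisting of some of its functions, with $\kappa(A)<\kappa(q)+\epsilon$. Suppose that its other functions have positive coefficients of $x^{d+2}$. If $\delta$ is small enough, every $\delta$-layout $\mathcal T$ of $A$ extends to an $\epsilon$-layout of $q$ that has one copy of $\mathcal K$ in each site of $\mathcal T$. The members of that site play the role of $A$, and the other functions of the copy are new.
\end{lemma}

\begin{proof}
At a site of $\mathcal T$ with first member $f_1$, add for each $b\in\mathcal K\setminus A$ the polynomial with local form $f_1^\flat+b-A_1$. For small $\delta$ it is strictly above $f_1$ outside the window. On each window of $\mathcal T$, then, only functions of its own copy reach the envelope.

In local coordinates this copy tends to $\mathcal K$ as $\delta\to0$. Transport the sites of $\mathcal K$ to it. Conditions (1) and (2) hold for small $\delta$, as does (3) between sites of the same copy. A transported guard has leading term $(\kappa(q)+\epsilon)u^d$. For $|u|\ge1/\delta$ it exceeds the old guard $(\kappa(A)+\delta)u^d$. Since adding functions only lowers $E$, condition (3) also holds between different copies.
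\end{proof}

\begin{lemma}[Doubling]\label{lem:double}
Let $A$ be a template of $y$ polynomials of degree less than $d$. For every $\epsilon>0$ there is an $\epsilon$-layout of $A$ with at most $y^2$ functions and $2y$ sites, in which each function belongs to exactly two sites. Its functions have degree at most $d$, and their coefficients of $x^d$ are less than $\epsilon$.
\end{lemma}

Explicit formulas are given in Appendix~\ref{app:double}.

\subsection{Quartics and Sextics}

Define $B(0,j)=1$ and $B(i,1)=2^i$. For $i\ge1$ and $j\ge2$, let
\[
B(i,j)=2y^2B(i-1,y^2),\qquad\text{where } y=B(i,j-1).
\]

\begin{lemma}\label{lem:layout}
For every $i\ge0$, every template $q$ of length $j$, and every $\epsilon>0$, there is an $\epsilon$-layout of $q$ with at most $B(i,j)$ sites in which each function belongs to exactly $2^i$ sites.
\end{lemma}

\begin{proof}
For $i=0$, use $q$ itself. For $j=1$, use the single function $f=\kappa(q)x^d$, with $2^i$ widely separated sites having $w=1$ and $P=f-q_1(x-x_0)$.

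Otherwise we may assume that $q_1$ has strictly the largest coefficient of degree $d$. Adding a common multiple of $x^d$ to the functions and of $u^d$ to the template preserves layouts, so we may assume that this coefficient is zero. Let $q'=(q_2,\ldots,q_j)$, so that $\kappa(q')<0$. Decrease $\epsilon$ until
\[
q_1(u)>(\kappa(q')+\epsilon)u^d\qquad\text{for }|u|\ge1/\epsilon .
\]

By induction on $j$, take an $\epsilon$-layout of $q'$ with multiplicity $2^i$ and $y\le B(i,j-1)$ sites. Add a tiny positive multiple of $x^{d+2}$ to its functions. At each site introduce the new member $P+w^dq_1((x-x_0)/w)$. Outside its window this member is above the old guard, so we obtain an $\epsilon$-layout $\mathcal K$ of $q$. The $y$ new members form a template $A$ of degree less than $d$.

Let $\delta$ be as in Lemma~\ref{lem:subst} for $\mathcal K$ and $A$. Let $\mathcal G$ be the $\delta$-layout of $A$ from Lemma~\ref{lem:double}. All its functions together form a template $G$ with $\kappa(G)<\delta$. By induction on $i$, there are arbitrarily accurate layouts of $G$ with multiplicity $2^{i-1}$. Substituting $\mathcal G$ into one of them gives a $\delta$-layout of $A$ with multiplicity $2^i$. Substituting $\mathcal K$ into the result gives the required layout. It has at most $B(i-1,y^2)\cdot2y\cdot y$ sites.
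\end{proof}

\begin{proof}[Proof of the lower bound of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:layout} with $d=2$, the template $(u,-u)$, and a small $\epsilon$. We obtain $n_1$ quartics and $n_12^{i-1}$ sites. At each site the points $u=-1$ and $u=1$ have different unique lowest functions.

Now use these $n_1$ quartics as the template for $d=4$. We obtain $n_2$ sextics and $n_22^i/n_1$ sites. For small $\epsilon$, each window contains at least $n_12^{i-1}$ breakpoints. The envelope thus has at least $n_24^i/2$ pieces, and they survive a perturbation that makes the functions distinct.

A routine induction gives $B(i,j)\le F_{i+3}(2j+1)$. Since $n_1\le2B(i,2)$ and $n_2\le n_1B(i,n_1)$, we have $n_2\le F_{i+O(1)}(2)$. Given $n$, choose $i=\alpha(n)-O(1)$ so that $n_2\le n$. Add $x^6$ to all the functions and take $\lfloor n/n_2\rfloor$ widely separated translates. This proves $\Lambda_7(n)\ge\Lambda_6(n)=\Omega(n4^{\alpha(n)})$. In the same way, the first step and~\eqref{eq:DS} give $\Lambda_4(n)=\Theta(n2^{\alpha(n)})$.

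For segments, carry out the second step with segments of degree 4, requiring members to be defined throughout their windows. In Lemmas~\ref{lem:subst} and~\ref{lem:layout}, a bounded domain takes the place of a positive coefficient of $x^{d+2}$. The only purpose of that coefficient was to keep a new function off the envelope outside its window. Hence $\Seg_5(n)\ge\Seg_4(n)=\Omega(n4^{\alpha(n)})$.
\end{proof}

\section{Discussion and Open Problems}\label{sec:discussion}

With $t=\lfloor(s-2)/2\rfloor$, we now have $\Lambda_s(n)=n\cdot2^{t\alpha(n)+O(\log\alpha(n))}$ for $2\le s\le7$. We conjecture that this holds for every fixed $s$, but our proof does not extend as it stands. Lemma~\ref{lem:transfer} uses the fact that a sequence of eight coefficients with four sign changes has only three steps without a change. With four such steps, $\gamma-\gamma'$ can take both the values $2$ and $-2$, and the comparison of coefficients fails.

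The polynomial factor in Theorem~\ref{thm:main} is also open. We expect that $\Lambda_6(n)=\Theta(n4^{\alpha(n)})$. At odd degrees we do not know whether any extra factor occurs. In particular, do quintics attain Pettie's bound $\lambda_5(n)=\Theta(n\alpha(n)2^{\alpha(n)})$?

\appendix

\section{Proof of Lemma~\ref{lem:runs}}\label{app:runs}

Part (2) is the reflection of Part (1). For Part (1), set
\[
a_k=p_k\,y(x)^k\Big/\binom7k,\qquad \beta_l=\sum_k\binom lk a_k .
\]
The substitution $y=y(x)t/(1+t)$ shows that the $\beta_l$ are, up to positive factors, the coefficients defining $\var(p;[z,x])$. So both $(a_k)$ and $(\beta_l)$ have four sign changes. It suffices to prove that the largest $|a_k|$ in run $j$ is at least $2^{-49}$ times every $|a_{k'}|$ in an earlier run. Multiplying $y$ by a large constant then gives the claim.

For $k\le l$, define $A(k,l)=\sum_r\binom{l-k}{r}a_{k+r}$. Then $A(k,k)=a_k$, $A(0,l)=\beta_l$, and
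\[
A(k,l)=A(k,l-1)+A(k+1,l)\qquad(k<l).
\]
From any nonzero entry we can therefore walk to the diagonal through entries of the same sign, shortening $[k,l]$ by one at each step. Start such walks at five alternating terms of $(\beta_l)$. Consecutive walks are disjoint paths in a planar triangular array, so their endpoints occur in the same order as their starting points. Hence walk $j$ ends in run $j$, \emph{however the walks are chosen}.

Suppose the desired inequality fails. Since there are only eight numbers $|a_k|$, there is a $\theta$ such that each is either \emph{small}, meaning at most $\theta$, or \emph{large}, meaning more than $2^7\theta$. Moreover, run $j$ is small and some earlier index is large.

Walk $j$ starts at an interval $[0,l]$ containing a large index and ends at an interval containing none. Consider its last interval containing a large index. That index is unique and is an endpoint of the interval. Its term determines the sign of this entry and of every shorter entry with the same endpoint. The walk could therefore have ended at this large index, which is outside run $j$. This is a contradiction. \qed

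\section{Proof of Lemma~\ref{lem:double}}\label{app:double}

Let $\theta\to0^+$. Implied constants depend on $A$ and $\epsilon$, and estimates on polynomials are coefficientwise.

\paragraph{The case $d=2$.}
Write $A_p=a_pu+b_p$, and take $f_p=\theta a_p(x^2-1)/2+\theta^2b_p$. Use the two sites $(x_0,w)=\pm(1,\theta)$, with $P=0$. At both sites $f_p^\flat=A_p+O(\theta)$. There are no non-members. On the opposite window the guard tends to $4\epsilon$, while $E$ tends to zero.

\paragraph{The case $d=4$.}
Write $A_p=a_pu^3+b_pu^2+\cdots$, where we may assume that the $a_p$ are distinct. For $(\xi,\eta)$ near $(-1,1)$, define a quartic $\Phi(\xi,\eta)$ in $x$ by $\Phi(-1,1)=0$ and
\[
\partial_\xi\Phi=\frac{(x-\xi)(x-\eta)^3}{(\eta-\xi)^3},\qquad
\partial_\eta\Phi=-\frac{(x-\xi)^3(x-\eta)}{(\eta-\xi)^3}.
\]
These equations are consistent, since both mixed derivatives equal $-3(x-\xi)^2(x-\eta)^2/(\eta-\xi)^4$. For $1\le r,c\le y$, put $\xi_r=-1+4\theta a_r$ and $\eta_c=1+4\theta a_c$.

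Let $P_r$ be the cubic Taylor polynomial at $\xi_r$ of $\Phi(\xi_r,1)+\theta^4b_r(x-1)^2$. Let $P'_c$ be the cubic Taylor polynomial at $\eta_c$ of $\Phi(-1,\eta_c)+\theta^4b_c(x+1)^2$. Define
\[
g_{rc}=\Phi(\xi_r,\eta_c)+\theta^4b_c(x-\xi_r)^2+\theta^4b_r(x-\eta_c)^2+h_{rc}.
\]
Here $h_{rc}$ is the unique cubic that makes $g_{rc}$ agree, in value and first derivative, with
\[
P_r+\theta^{10}A_c\!\left(\frac{x-\xi_r}{\theta^3}\right)\ \text{at }\xi_r
\qquad\text{and with}\qquad
P'_c+\theta^{10}A_r\!\left(\frac{x-\eta_c}{\theta^3}\right)\ \text{at }\eta_c .
\]
The functions of the layout are $f_{rc}=\theta^2g_{rc}$. All sites have scale $w=\theta^3$. The site at $\xi_r$ has polynomial $\theta^2P_r$ and members $(f_{rc})_c$. The site at $\eta_c$ has polynomial $\theta^2P'_c$ and members $(f_{rc})_r$. The sites are at mutual distance $\Omega(\theta)$, so their windows are disjoint.

We verify the conditions at $\xi_r$; the computation at $\eta_c$ is symmetric. With $t=x-\xi_r$, integrating $\partial_\eta\Phi$ gives
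\[
\Phi(\xi_r,\eta_c)-\Phi(\xi_r,1)=(\theta a_c+O(\theta^2))\,t^3+O(\theta)\,t^4 .
\]
Also $\theta^4b_r\left((x-\eta_c)^2-(x-1)^2\right)=O(\theta^5)$. The interpolation data for $h_{rc}$ are thus $O(\theta^5)$, and so is $h_{rc}$. The coefficients of $t^2,t^3,t^4$ in $g_{rc}-P_r$ are therefore
\[
\theta^4b_c+O(\theta^5),\qquad \theta a_c+O(\theta^2),\qquad O(\theta).
\]
It follows that $f_{rc}^\flat=A_c+O(\theta)$, which is condition (1).

For $r'\ne r$, integrating $\partial_\xi\Phi$ shows that on the window of $\xi_r$,
\[
g_{r'c}-g_{rc}=\tfrac12(\xi_{r'}-\xi_r)^2+O(\theta^3)>0 .
\]
This is condition (2). On all other windows $|u|=\Omega(\theta^{-2})$, and there the guard $\epsilon u^4$ exceeds $f_{rc}^\flat$. This is condition (3). Finally, the coefficient of $x^4$ in $f_{rc}$ is $O(\theta^3)$. \qed

\end{document}
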